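\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^{n-1}}
\newcommand{\A}{\mathcal A}
\newcommand{\RR}{\mathcal R}
\newcommand{\PP}{\mathcal P}
\newcommand{\Mf}{M_{\operatorname{full}}}

\begin{document}

\title{The sharp Sobolev range for the spherical maximal function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the spherical maximal operator on $\R^n$, $n\ge2$, satisfies $\|\nabla \Mf f\|_p\le C\|\nabla f\|_p$ if and only if $p>\frac{2n-1}{2n-2}$. The inequality was known for $p>\frac n{n-1}$, and Haj{\l}asz and Liu asked whether it holds for all $p>1$. We control the gradient by products of two averages with a common radius, and we follow the approach of Roncal, Shrivastava and Shuin to maximal functions of product type to obtain a sparse bound. Weighted estimates and the same range for maximal potentials also follow.
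\end{abstract}
\maketitle

\section{Introduction}

The regularity theory of maximal operators asks how much smoothness survives a supremum of averages. It began with Kinnunen's theorem \cite{Kin} that the Hardy--Littlewood maximal operator $M$ is bounded on $W^{1,p}(\R^n)$ for $p>1$. His argument applies to any sublinear operator that commutes with translations and is bounded on $L^p$, see \cite{HO}. The difficult questions therefore concern exponents for which the $L^p$ bound is false. For $M$ the only such exponent is $p=1$, see \cite{HO,Lui2,Tan}. For the spherical maximal operator there is a whole interval of them, and that interval is the subject of this paper.

\subsection{The spherical maximal function on Sobolev spaces}

Let $n\ge2$ and let $\sigma$ be the normalized surface measure on $\Sp$. For real-valued $f$ put
\[
\A_tf(x)=\int_{\Sp}f(x+t\omega)\,d\sigma(\omega),\qquad \Mf f(x)=\sup_{t>0}|\A_tf(x)|.
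\]
By the theorems of Stein \cite{Ste} and Bourgain \cite{Bou}, $\Mf$ is bounded on $L^p$ exactly when $p>\frac n{n-1}$. Kinnunen's argument gives
\begin{equation}\label{kin}
|\nabla\Mf f|\le \Mf(|\nabla f|),
\end{equation}
and hence, for these exponents,
\begin{equation}\label{main}
\|\nabla\Mf f\|_{L^p(\R^n)}\le C\|\nabla f\|_{L^p(\R^n)}.
\end{equation}

Haj{\l}asz and Liu \cite{HL1,HL2} raised the problem of what happens for $1<p\le\frac n{n-1}$. The maximal function of a bump decays like $|x|^{1-n}$, so there is no bound on $W^{1,p}$. This does not exclude \eqref{main}. For $1<p<n$, let $\dot W^{1,p}$ be the space of $f\in L^{np/(n-p)}$ with $\nabla f\in L^p$. In \cite{HL2} the spherical maximal function is related to a class of \emph{maximal potentials}, which are shown to map $L^p$ to $\dot W^{1,p}$ for $\frac n{n-1}<p<n$. The authors ask whether these bounds, and the boundedness of $\Mf$ on $\dot W^{1,p}$, persist for all $1<p<n$. Fractional spherical maximal operators were studied later in \cite{BRS}. To my knowledge, \eqref{main} had been neither proved nor disproved for any $1<p\le\frac n{n-1}$. We show that it holds in the upper half of this interval and fails in the lower half.

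\subsection{Maximal functions of product type}

Roncal, Shrivastava and Shuin \cite{RSS} introduced the operator $\sup_{t}\A_tf_1\,\A_tf_2$, in which two spherical means share one radius. Building on Lacey's work \cite{Lac}, they proved sparse bounds for it by combining Calder\'on--Zygmund decompositions with single-scale improving and continuity estimates. In this way they found inequalities that are lost if the two suprema are taken separately. Their method was extended to other bilinear averages in \cite{PS}.

A common radius is also hidden in \eqref{main}. At an optimal radius the derivative of $\A_tf(x)$ in $t$ vanishes. If this derivative receives its contributions from one small cap, then the gradient in $x$ nearly vanishes too. A large gradient thus requires two separated contributions on the same sphere, and this leads to a product of two averages. Once a point $b$ is fixed in the first factor, the radius is essentially $|x-b|$, and no supremum is left in the second factor. We estimate the first factor in $L^1$ and the second in $L^{n/(n-1)}$. The critical exponent is the arithmetic mean of these two. We use the scheme of \cite{RSS} rather than its theorems, which require exponents above $\frac n{n-1}$.

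Several other ideas are borrowed. Differentiating at an optimal radius, and exploiting optimality to produce cancellation, go back to Luiro \cite{Lui1,Lui2}. Discarding one dominant direction is in the spirit of Bourgain and Guth \cite{BG}. Energy estimates on light cones are a familiar tool for products of waves, see \cite{Tao}. The second moment computation in the counterexample is a discrete form of Mattila's argument for projections \cite{Mat}.

Section \ref{s:res} contains the statements and Section \ref{s:not} the background. In Section \ref{s:sob} we deduce the Sobolev estimates from the sparse bound, and in Section \ref{s:comp} we compare them with the consequences of \eqref{kin}. The sparse bound is proved in Section \ref{s:sparse}. The counterexamples are in Section \ref{s:nec}.

\section{Main results}\label{s:res}

Throughout the paper,
\[
p_n=\frac{2n-1}{2n-2},\qquad q_n=2p_n=1+\frac n{n-1}.
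\]

\begin{theorem}\label{t:sob}
Let $n\ge2$ and $1\le p<\infty$. Then \eqref{main} holds for all $f\in C_c^\infty(\R^n)$ if and only if $p>p_n$. For $1<p<n$, the operator $\Mf$ is bounded on $\dot W^{1,p}(\R^n)$ if and only if $p>p_n$.
\end{theorem}

In the plane, for example, \eqref{main} holds exactly for $p>3/2$, whereas the $L^p$ bound requires $p>2$.

The positive part is a case of a theorem on maximal potentials. For $\Omega\in C^\infty(\Sp;\R^N)$ and $F:\R^n\to\R^N$ define
\begin{gather*}
\A_s^\Omega F(x)=\int_{\Sp}\Omega(\omega)\cdot F(x+s\omega)\,d\sigma(\omega),\\
u(x,t)=\int_t^\infty\A^\Omega_sF(x)\,ds,\qquad \PP_\Omega F(x)=\sup_{t>0}|u(x,t)|.
\end{gather*}
Thus $u$ is a truncated potential whose kernel is homogeneous of degree $1-n$. If $\Omega(\omega)=\omega$ and $F=\nabla f$, then
\begin{equation}\label{special}
u(x,t)=-\A_tf(x),\qquad \PP_\Omega F=\Mf f.
\end{equation}

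\begin{theorem}\label{t:pot}
Let $n\ge2$ and $\Omega\in C^\infty(\Sp;\R^N)$. The inequality
\[
\|\nabla\PP_\Omega F\|_{L^p(w)}\le C\|F\|_{L^p(w)},\qquad F\in C_c^\infty(\R^n;\R^N),
\]
holds in each of the following cases:
\begin{itemize}
\item $p_n<p<\infty$ and $w=1$;
\item $p_n<p<q_n$ and $w\in A_{p/p_n}\cap\operatorname{RH}_{(q_n/p)'}$.
\end{itemize}
For $N=1$, $\Omega=1$ and $w=1$ it fails whenever $1\le p\le p_n$.
\end{theorem}

These estimates come from a sparse bound for the gradient. Write
\[
\Lambda_{\rho,\tau}(F,h)=\sup_{\mathcal S}\sum_{Q\in\mathcal S}|Q|\,\langle F\rangle_{Q,\rho}\langle h\rangle_{Q,\tau},
\]
where the supremum is over sparse collections; the notation is explained in Section \ref{s:not}.

\begin{theorem}\label{t:sparse}
Let $n\ge2$, $\Omega\in C^\infty(\Sp;\R^N)$ and $p_n<\rho<\infty$. For all $F\in C_c^\infty(\R^n;\R^N)$ and all bounded, compactly supported $h\ge0$,
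\[
\int_{\R^n}|\nabla\PP_\Omega F|\,h\le C\Lambda_{\rho,q_n'}(F,h).
\]
In particular, $\int|\nabla\Mf f|\,h\le C\Lambda_{\rho,q_n'}(\nabla f,h)$ for $f\in C_c^\infty$.
\end{theorem}

The limiting pair $(p_n,q_n')$ gives equality in both of the following conditions.

\begin{proposition}\label{p:nec}
Let $1\le\rho,\tau<\infty$ with $\frac1\rho+\frac1\tau>1$. If $\int|\nabla\Mf f|\,h\le C\Lambda_{\rho,\tau}(\nabla f,h)$ for all $f$ and $h$ as above, then $\rho\ge p_n$ and $\frac n\rho+\frac1\tau\le n$.
\end{proposition}

\begin{remark}
Theorem \ref{t:sob} also holds for $\sup_t\A_t|f|$. For the positive part one mollifies $|f|$, and the counterexamples are non-negative. The potentials in \cite{HL2} are allowed to have $C^1$ kernels, while we treat only smooth ones. We do not decide whether a weak type inequality holds at $p=p_n$.
\end{remark}

\section{Notations and definitions}\label{s:not}

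Constants implicit in $\lesssim$ may depend on $n$, the exponents, the weight and the smooth functions on the sphere that are involved. For a cube $Q$ of side length $\ell(Q)$ we put $\langle F\rangle_{Q,p}=(|Q|^{-1}\int_Q|F|^p)^{1/p}$ and $\langle F\rangle_Q=\langle F\rangle_{Q,1}$. A weight $w$ is in $A_p$ if $\langle w\rangle_Q\langle w^{1-p'}\rangle_Q^{p-1}\lesssim1$ for all cubes, and in $\operatorname{RH}_s$ if $\langle w\rangle_{Q,s}\lesssim\langle w\rangle_Q$ for all cubes.

\subsection{Sparse forms}

A subset $\mathcal S$ of a dyadic lattice is \emph{sparse} if there are pairwise disjoint sets $E_Q\subset Q$, $Q\in\mathcal S$, with $|E_Q|\ge|Q|/2$. We use three known facts.

First, the triples $3I$ of the standard dyadic cubes can be split into $3^n$ dyadic lattices \cite{LN}.

Second, let $T^*$ be $M$, or the maximal truncation of a singular integral whose kernel is smooth away from $0$, homogeneous of degree $-n$ and of mean zero on $\Sp$. Then, see \cite{HRT,LN},
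\begin{equation}\label{cz}
\int T^*F\,|h|\lesssim\Lambda_{1,1}(F,h).
\end{equation}

Third, if $1\le\rho<p<q\le\infty$ and $w\in A_{p/\rho}\cap\operatorname{RH}_{(q/p)'}$, then by \cite[Section 6]{BFP}
\begin{equation}\label{bfp}
\Lambda_{\rho,q'}(F,h)\lesssim\|F\|_{L^p(w)}\|h\|_{L^{p'}(w^{1-p'})}.
\end{equation}

\subsection{Spherical means}

Let $\Theta\in C^\infty(\Sp;\R^N)$. Differentiation gives
\begin{equation}\label{ds}
\partial_s\A_s^\Theta F=\sum_{l=1}^n\A_s^{\omega_l\Theta}\,\partial_lF.
\end{equation}
By stationary phase \cite[Chapter VIII]{Ste2}, for $|\xi|\ge1/2$,
\begin{equation}\label{phase}
\int_{\Sp}\Theta(\omega)e^{i\omega\cdot\xi}\,d\sigma(\omega)=\sum_\pm e^{\pm i|\xi|}\Big(c_\pm|\xi|^{-\frac{n-1}2}\,\Theta\big(\pm\xi/|\xi|\big)+\beta_\pm(\xi)\Big).
\end{equation}
Here $c_\pm$ depend only on $n$, and $\beta_\pm$ are symbols of order $-\frac{n+1}2$.

Let $\sum_{\nu\ge0}P_\nu$ be a standard Littlewood--Paley decomposition of the identity, where for $\nu\ge1$ the multiplier of $P_\nu$ is supported in $2^{\nu-1}\le|\xi|\le2^{\nu+1}$. There is $\varepsilon\in(0,1)$ such that
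\begin{equation}\label{decay}
\Big\|\sup_{1/2\le s\le3}|\A_s^\Theta P_\nu F|\Big\|_4\lesssim2^{-\varepsilon\nu}\|P_\nu F\|_4,\qquad\nu\ge1.
\end{equation}
For $n\ge3$ this follows by interpolating the classical $L^2$ bound $O(2^{-\nu(n-2)/2})$ with the trivial $L^\infty$ bound. For $n=2$ it is the frequency-localized circular maximal estimate of Mockenhaupt, Seeger and Sogge \cite{MSS}, which applies to multipliers of the form \eqref{phase}.

\section{Proofs of the Sobolev estimates}\label{s:sob}

Fix $\Omega$. For $e\in\R^n$ we introduce the $\R^n$-valued average
\[
\RR_s^eF(x)=\int_{\Sp}(\omega-e)\,\big(\Omega(\omega)\cdot F(x+s\omega)\big)\,d\sigma(\omega),
\]
so that $\RR^e_sF=\RR^0_sF-e\,\A_s^\Omega F$. Let $K(y)=|\Sp|^{-1}|y|^{1-n}\Omega(y/|y|)$ and
\[
T^*F(x)=\sum_{l=1}^n\sup_{t>0}\Big|\int_{|y|>t}\partial_lK(y)\cdot F(x+y)\,dy\Big|.
\]
The divergence theorem on an annulus shows that $\partial_lK$ has mean zero on $\Sp$. Hence \eqref{cz} applies to $T^*$.

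\subsection{The gradient at an optimal radius}

\begin{lemma}\label{l:grad}
If $F\in C_c^\infty$, then $\PP_\Omega F$ is Lipschitz. At each point $x$ of differentiability, either $|\nabla\PP_\Omega F(x)|\lesssim T^*F(x)+|F(x)|$, or $u(x,\cdot)$ has a global maximum or minimum at some $t>0$ for which
\[
|\nabla\PP_\Omega F(x)|\le T^*F(x)+|\RR_t^0F(x)|.
\]
\end{lemma}

\begin{proof}
We have $u(x,t)=\int_{|y|>t}K(y)\cdot F(x+y)\,dy$. So $u$ and $\nabla_xu$ are bounded and continuous on $\R^n\times[0,\infty)$, and $\PP_\Omega F$ is Lipschitz. Since $u(x,t)=0$ for large $t$, there are $t\ge0$ and a sign such that $\PP_\Omega F(x)=\pm u(x,t)$. The function $\PP_\Omega F\mp u(\cdot,t)$ is non-negative and vanishes at $x$. Therefore $\nabla\PP_\Omega F(x)=\pm\nabla_xu(x,t)$. For $t>0$, integration by parts gives
\[
\partial_{x_l}u(x,t)=-\int_{|y|>t}\partial_lK(y)\cdot F(x+y)\,dy-\A_t^{\omega_l\Omega}F(x).
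\]
This is the second alternative. If the optimal radius is $0$, let $t\to0$ in the same formula.
\end{proof}

\subsection{Proofs of Theorems \ref{t:sob} and \ref{t:pot}: sufficiency}

We assume Theorem \ref{t:sparse}. Let $p_n<p<q_n$ and $w\in A_{p/p_n}\cap\operatorname{RH}_{(q_n/p)'}$. By the openness of the Muckenhoupt classes, $w\in A_{p/\rho}$ for some $\rho\in(p_n,p)$. The weighted inequality follows from Theorem \ref{t:sparse}, \eqref{bfp} and duality. For $w=1$ and $p\ge q_n>\frac n{n-1}$ we use instead the bound
\[
|\nabla\PP_\Omega F|\lesssim T^*F+\Mf(|F|),
\]
which follows from Lemma \ref{l:grad}. By \eqref{special}, we obtain \eqref{main} for all $p_n<p<\infty$.

Now let $p_n<p<n$. The operator $\PP_\Omega$ is sublinear and is dominated by the Riesz potential of order one of $|F|$. It is therefore continuous from $L^p$ to $L^{np/(n-p)}$. Approximation and weak compactness in $L^p$ extend the gradient bound to all $F\in L^p$. Finally, \eqref{special} extends by density to $f\in\dot W^{1,p}$, with spherical means defined by traces. So $\Mf$ is bounded on $\dot W^{1,p}$.\qed

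\section{Comparing Theorem \ref{t:pot} with the $L^p$ theory}\label{s:comp}

If $f\in C_c^\infty$ is not zero, then $\Mf(|\nabla f|)(x)\gtrsim|x|^{1-n}$ for large $x$. So \eqref{kin} can give an estimate in $L^p(|x|^a)$ only if
\[
a<(n-1)p-n.
\]
On the other hand, $|x|^a\in A_s$ when $-n<a<n(s-1)$, and $|x|^a\in\operatorname{RH}_s$ when $a>-n/s$. For $p_n<p<q_n$, Theorem \ref{t:pot} therefore gives \eqref{main} in $L^p(|x|^a)$ whenever
\[
-n+\frac{np}{q_n}<a<(n-1)p-n+\frac p{q_n}.
\]
Thus the weighted estimates go beyond \eqref{kin} even for $\frac n{n-1}<p<q_n$.

\section{Sparse domination: proof of Theorem \ref{t:sparse}}\label{s:sparse}

For $t>0$ and an integer $j\ge4$, divide the interval
\[
I_{t,j}=[t-2^{-j}t,\ t+2^{-j}t]
\]
into four equal subintervals, its \emph{quarters}. Define
\[
O^e_{t,j}F(x)=\max_{J,J'}\Big|\frac1{|J|}\int_J\RR_s^eF(x)\,ds-\frac1{|J'|}\int_{J'}\RR_s^eF(x)\,ds\Big|,
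\]
where $J,J'$ run over the quarters, and put
\[
D_{t,j}F(x)=\min_{|e|=1}O^e_{t,j}F(x),\qquad O_jF(x)=\sup_{t>0}\max_{|e|=1}O^e_{t,j}F(x).
\]
Each $O^e_{t,j}F(x)$ is a seminorm in $F$. The minimum $D_{t,j}$ is not sublinear, but it satisfies
\begin{equation}\label{stable}
D_{t,j}(F+G)\le D_{t,j}F+\max_{|e|=1}O^e_{t,j}G.
\end{equation}
Unless stated otherwise, functions in this section are bounded, Borel and compactly supported. Implicit constants do not depend on $j$.

\begin{lemma}\label{l:point}
For $F\in C_c^\infty$ we have, almost everywhere,
\[
|\nabla\PP_\Omega F|\lesssim T^*F+MF+\sum_{j\ge4}\sup_{t>0}D_{t,j}F.
\]
\end{lemma}

The next lemma is the estimate of product type that determines the exponent $p_n$.

\begin{lemma}\label{l:key}
We have $\big\|\sup_{1\le t\le2}D_{t,j}F\big\|_{q_n}\lesssim\|F\|_{p_n}$.
\end{lemma}

\begin{lemma}\label{l:err}
{\rm(i)} We have $\|O_jF\|_4\lesssim2^{-\varepsilon j}\|F\|_4$, with $\varepsilon$ as in \eqref{decay}.

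{\rm(ii)} Let $B=\sum_PB_P$, where the cubes $P$ are disjoint and $\ell(P)\le12\cdot4^{-j}t$. Suppose that $B_P$ is supported in $P$, has mean zero and satisfies $\langle B_P\rangle_P\le1$. Then $O^e_{t,j}B\lesssim2^{-j}$ everywhere, for all $|e|=1$.
\end{lemma}

We first derive the theorem from these lemmas.

\subsection{Proof of Theorem \ref{t:sparse}}

By Lemma \ref{l:point} and \eqref{cz}, only the sum over $j$ has to be estimated. If $I$ is a standard dyadic cube of side $2^{k+2}$ and $Q=3I$, set
\[
D_{Q,j}F=\chi_I\sup_{2^k\le t\le2^{k+1}}D_{t,j}F.
\]
This function is supported in $Q$ and depends only on $F\chi_Q$. Rescaling Lemma \ref{l:key} gives
\begin{equation}\label{resc}
\langle D_{Q,j}F\rangle_{Q,q_n}\lesssim\langle F\rangle_{Q,p_n}.
\end{equation}
Also $\sup_tD_{t,j}F=\sup_QD_{Q,j}F$. We split the cubes $Q$ into $3^n$ lattices and use monotone convergence. It then suffices to bound
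\begin{equation}\label{finite}
\int h\sum_{j\ge4}\sup_{Q\in\mathcal F}D_{Q,j}F
\end{equation}
uniformly over finite subsets $\mathcal F$ of one lattice.

Let $Q_0$ be a cube of that lattice. Its \emph{stopping cubes} are the maximal dyadic $P\subset Q_0$ with $\langle F\rangle_{P,\rho}>2\langle F\rangle_{Q_0,\rho}$. Their total measure is at most $|Q_0|/2$. Let $\mathcal Q$ consist of the dyadic $Q\subseteq Q_0$ that lie in no stopping cube. We claim that, for some $c>0$,
\begin{equation}\label{claim}
\Big\langle\sup_{Q\in\mathcal Q}D_{Q,j}F\Big\rangle_{Q_0,q_n}\lesssim2^{-cj}\langle F\rangle_{Q_0,\rho}.
\end{equation}
Granting this, sum in $j$ and apply H\"older's inequality. The cubes of $\mathcal Q$ then contribute $\lesssim|Q_0|\langle F\rangle_{Q_0,\rho}\langle h\rangle_{Q_0,q_n'}$ to \eqref{finite}. Start from the maximal cubes of $\mathcal F$ and repeat inside every stopping cube. After finitely many generations $\mathcal F$ is exhausted. The cubes that played the role of $Q_0$ form a sparse collection, and the theorem follows.

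To prove \eqref{claim}, normalize $\langle F\rangle_{Q_0,\rho}=1$. Then $\langle F\rangle_{P,\rho}\lesssim1$ for each stopping cube, and $|F|\le2$ almost everywhere on the rest of $Q_0$. Put $\lambda=2^{\varepsilon j/2}$ and $F^\lambda=F\chi_{\{|F|>\lambda\}}$, and define
\[
B_P=\Big(F^\lambda-\frac1{|P|}\int_PF^\lambda\Big)\chi_P,\qquad G=F\chi_{Q_0}-\sum_PB_P.
\]
Then
\begin{equation}\label{czd}
\|G\|_\infty\lesssim\lambda,\qquad\langle B_P\rangle_{P,p_n}^{p_n}\lesssim\lambda^{p_n-\rho}\le1.
\end{equation}

Let $Q\in\mathcal Q$. Every stopping cube that meets $Q$ is strictly contained in $Q$. Let $B^Q$ be the sum of the $B_P$ with $P\subset Q$ and $\ell(P)\ge4^{-j}\ell(Q)$. Lemma \ref{l:err}(ii) applies to the remaining $P\subset Q$, so \eqref{stable} gives
\[
D_{Q,j}F\le D_{Q,j}B^Q+O_jG+C2^{-j}.
\]
Since $q_n\le3$, Lemma \ref{l:err}(i) yields $\langle O_jG\rangle_{Q_0,q_n}\lesssim2^{-\varepsilon j}\lambda=2^{-\varepsilon j/2}$.

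By \eqref{czd} we have $\langle B^Q\rangle_{Q,p_n}\lesssim1$, and each $B_P$ occurs in at most $2j$ of the functions $B^Q$. Hence \eqref{resc} implies
\[
\sum_{Q\in\mathcal Q}\|D_{Q,j}B^Q\|_{q_n}^{q_n}\lesssim\sum_{Q\in\mathcal Q}|Q|\langle B^Q\rangle_{Q,p_n}^{q_n}\lesssim\sum_{Q\in\mathcal Q}\|B^Q\|_{p_n}^{p_n}\lesssim j\lambda^{p_n-\rho}|Q_0|.
\]
As $\rho>p_n$, this decays exponentially in $j$, and \eqref{claim} is proved.\qed

\subsection{Proof of Lemma \ref{l:point}}

By Lemma \ref{l:grad}, it suffices to estimate $\RR^0_tF(x)$ when $u(x,\cdot)$ has a global extremum at $t>0$. Recall that $\partial_su(x,s)=-\A_s^\Omega F(x)$. So, of the means of $\A_s^\Omega F(x)$ over the two halves of $I_{t,j}$, one is non-negative and the other is non-positive. There is therefore a convex combination $\mu_j$ of the uniform probability measures on these halves with
\[
\int\A_s^\Omega F(x)\,d\mu_j(s)=0.
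\]
It follows that the vector $V_j=\int\RR_s^eF(x)\,d\mu_j(s)$ does not depend on $e\in\R^n$.

Both $\mu_j$ and $\mu_{j+1}$ are convex combinations of the uniform probability measures on the quarters of $I_{t,j}$. Hence $|V_{j+1}-V_j|\le O^e_{t,j}F(x)$ for every $e$, and so
\[
|V_{j+1}-V_j|\le D_{t,j}F(x).
\]
Taking $e=0$, we see that $|V_4|\lesssim MF(x)$ and that $V_j\to\RR_t^0F(x)$. Summing the differences completes the proof.\qed

\subsection{Proof of Lemma \ref{l:err}}

(i) For $|e|=1$, the components of $\RR_s^e$ are combinations, with bounded coefficients, of the operators $\A_s^\Theta$ with $\Theta\in\{\Omega,\omega_1\Omega,\dots,\omega_n\Omega\}$. For $1\le t\le2$,
\[
O^e_{t,j}G\lesssim\min\Big\{\sup_{1/2\le s\le3}|\RR^e_sG|,\ 2^{-j}\sup_{1/2\le s\le3}|\partial_s\RR^e_sG|\Big\}.
\]
By \eqref{ds}, this gives $O^e_{t,j}P_0F\lesssim2^{-j}MF$. For $\nu\ge1$, \eqref{ds}, \eqref{decay} and Bernstein's inequality give
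\[
\Big\|\sup_{1\le t\le2}\max_{|e|=1}O^e_{t,j}P_\nu F\Big\|_4\lesssim2^{-\varepsilon\nu}\min\{1,2^{\nu-j}\}\|P_\nu F\|_4.
\]
After rescaling to $2^k\le t\le2^{k+1}$, the operator $P_\nu$ becomes the homogeneous projection $\dot P_{\nu-k}$ to frequencies of size $2^{\nu-k}$. Bound the supremum in $k$ by the $\ell^4$ norm and use $\sum_k\|\dot P_kF\|_4^4\lesssim\|F\|_4^4$. We obtain
\[
\|O_jF\|_4\lesssim\Big(2^{-j}+\sum_{\nu\ge1}2^{-\varepsilon\nu}\min\{1,2^{\nu-j}\}\Big)\|F\|_4\lesssim2^{-\varepsilon j}\|F\|_4.
\]

(ii) We may take $t=1$ and $x=0$. The mean of $\RR_s^eB(0)$ over a quarter $J$ is the integral of $B$ against a kernel supported in the annulus $\{|y|\in J\}$. Inside the annulus, the kernel and its gradient are $O(2^j)$. By cancellation, the cubes contained in the annulus contribute $O(2^j4^{-j})$ in total. The cubes that meet its boundary have total measure $O(4^{-j})$, so they also contribute $O(2^{-j})$.\qed

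\subsection{Proof of Lemma \ref{l:key}}

We need a continuity estimate for averages over spheres through a fixed point. Put $r=\frac n{n-1}$ and $\Sigma=\{\frac34\le|x|\le\frac94\}$. For $b\in\R^n$, $|\theta|\le\frac14$ and $x\in b+\Sigma$, define the linear operator
\[
H_{b,\theta}G(x)=\RR^{e}_{|x-b|+\theta}G(x),\qquad\text{where }e=\frac{b-x}{|b-x|}.
\]

\begin{lemma}\label{l:cont}
We have $\|H_{b,\theta}G-H_{b,0}G\|_{L^r(b+\Sigma)}\lesssim|\theta|^{1/r}\|G\|_r$.
\end{lemma}

\begin{proof}
We may assume $b=0$, so that $e=-x/|x|$, and we write $H_\theta$ for $H_{0,\theta}$.

\textbf{Step I: the $L^1$ estimate.} We show that, for $g\ge0$,
\begin{equation}\label{L1}
\int_\Sigma\int_{\Sp}|\omega-e|\,g\big(x+(|x|+\theta)\omega\big)\,d\sigma(\omega)\,dx\lesssim\|g\|_1.
\end{equation}
This says that a certain measure has bounded density, so it suffices to take $g$ continuous. Let $\Phi_y(x)=|x-y|-|x|$. If $y=x+(|x|+\theta)\omega$, then $\Phi_y(x)=\theta$ and $\nabla\Phi_y(x)=e-\omega$. Integrate the left side of \eqref{L1} in $\theta$ over an interval $J\subset[-\frac14,\frac14]$. By polar coordinates and the coarea formula, the result is at most a constant times
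\[
\int g(y)\int_{\Sigma\cap\{\Phi_y\in J\}}|\nabla\Phi_y|\,dx\,dy=\int g(y)\int_J\mathcal H^{n-1}\big(\Sigma\cap\{\Phi_y=\theta\}\big)\,d\theta\,dy.
\]
The set $\{\Phi_y=\theta\}$ lies in the zero set of the polynomial
\[
x\mapsto\big(|y|^2-\theta^2-2x\cdot y\big)^2-4\theta^2|x|^2.
\]
For $\theta\neq0$ this polynomial has degree two, because $n\ge2$. Its zero set therefore has $\mathcal H^{n-1}$ measure $O(1)$ in $\Sigma$, and the integral is $O(|J|\|g\|_1)$. Dividing by $|J|$ and shrinking $J$ proves \eqref{L1}. Consequently $H_\theta:L^p(\R^n)\to L^p(\Sigma)$ is bounded for $1\le p\le\infty$, uniformly in $\theta$.

\textbf{Step II: the $L^2$ estimate.} We show that, for $\nu\ge1$,
\begin{equation}\label{L2}
\|H_\theta P_\nu G\|_{L^2(\Sigma)}\lesssim2^{-\nu(n-1)/2}\|G\|_2.
\end{equation}
Apply \eqref{phase} at $s\xi$, for $1/2\le s\le3$, with $\Theta=\Omega$ and $\Theta=\omega_l\Omega$. The multipliers $e^{\pm is|\xi|}\beta_\pm(s\xi)$ and their $s$-derivatives are $O(2^{-\nu(n-1)/2})$ on the support of $\widehat{P_\nu G}$. By the fundamental theorem of calculus and Plancherel's theorem, their contribution satisfies \eqref{L2} even after taking the supremum in $s$.

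The principal terms contribute $s^{-(n-1)/2}\sum_\pm(\nabla_x\psi_\pm-e\,\partial_s\psi_\pm)$ to $\RR^e_sP_\nu G$, where
\[
\psi_\pm(x,s)=\frac{c_\pm}{(2\pi)^n}\int e^{i(x\cdot\xi\pm s|\xi|)}\,\frac{\Omega(\pm\xi/|\xi|)\cdot\widehat{P_\nu G}(\xi)}{\pm i|\xi|^{(n+1)/2}}\,d\xi.
\]
Each $\psi=\psi_\pm$ is a smooth solution of the wave equation. Its conserved energy $\int_{\R^n}(|\nabla_x\psi|^2+|\partial_s\psi|^2)\,dx$ is $O(2^{-\nu(n-1)}\|G\|_2^2)$. For $s>\theta$, the divergence theorem gives
\[
\frac d{ds}\int_{|x|<s-\theta}\big(|\nabla_x\psi|^2+|\partial_s\psi|^2\big)\,dx=\int_{|x|=s-\theta}\Big|\nabla_x\psi+\frac x{|x|}\partial_s\psi\Big|^2d\mathcal H^{n-1}.
\]
Integrating in $s$ and recalling that $e=-x/|x|$, we find
\[
\int_{\R^n}\big|(\nabla_x\psi-e\,\partial_s\psi)(x,|x|+\theta)\big|^2dx\lesssim2^{-\nu(n-1)}\|G\|_2^2.
\]
This proves \eqref{L2}.

\textbf{Step III: interpolation.} Since $\frac1r=(1-\frac2n)+\frac2n\cdot\frac12$, Steps I and II give
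\[
\|H_\theta P_\nu G\|_{L^r(\Sigma)}\lesssim2^{-\nu(n-1)/n}\|G\|_r=2^{-\nu/r}\|G\|_r,\qquad\nu\ge0.
\]
The same bound holds with $\omega_l\Omega$ in place of $\Omega$. By \eqref{ds} and Bernstein's inequality, it follows that $\|\partial_\theta H_\theta P_\nu G\|_{L^r(\Sigma)}\lesssim2^{\nu-\nu/r}\|G\|_r$. As $0<1/r<1$,
\[
\|H_\theta G-H_0G\|_{L^r(\Sigma)}\lesssim\sum_{\nu\ge0}2^{-\nu/r}\min\{1,2^\nu|\theta|\}\,\|G\|_r\lesssim|\theta|^{1/r}\|G\|_r.\qedhere
\]
\end{proof}

We now prove Lemma \ref{l:key}. Let $\delta=2^{-j}\le\frac1{16}$ and put
\[
W_bG(x)=\chi_\Sigma(x-b)\,\frac1\delta\int_{-4\delta}^{4\delta}|H_{b,\theta}G(x)-H_{b,0}G(x)|\,d\theta.
\]
By Lemma \ref{l:cont} and Minkowski's inequality,
\begin{equation}\label{W}
\|W_bG\|_r^r\lesssim\delta\|G\|_r^r\qquad\text{for every }b\in\R^n.
\end{equation}
For $m\in\Z$ write $F^{(m)}=F\chi_{\{|F|>2^m\}}$ and $F_{(m)}=F-F^{(m)}$.

Fix $x$ and $t\in[1,2]$ with $D:=D_{t,j}F(x)>0$. Consider the annulus $U=\{b:|b-x|\in I_{t,j}\}$. There is a constant $C_0$ such that, for every $G$ and every unit vector $e$,
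\[
O^e_{t,j}G(x)\le a(G):=\frac{C_0}\delta\int_U|G(b)|\,db.
\]
In particular $a(F)\ge D$. Hence there is a largest integer $m$ with $a(F^{(m)})>D/2$. Then $a(F^{(m+1)})\le D/2$, and for \emph{every} unit vector $e$,
\[
O^e_{t,j}F_{(m+1)}(x)\ge O^e_{t,j}F(x)-a(F^{(m+1)})\ge D/2.
\]
Given $b\in U$, we use this with $e=(b-x)/|b-x|$. The interval $I_{t,j}$ contains $|x-b|$, and its length lies between $2\delta$ and $4\delta$. Subtracting $H_{b,0}F_{(m+1)}(x)$ from both means in the definition of $O^e_{t,j}$, we get
\[
D\lesssim W_bF_{(m+1)}(x),\qquad b\in U.
\]
Combine the $r$-th power of this inequality with $D<2a(F^{(m)})$. This gives the bound of product type
\[
D^{1+r}\lesssim\frac1\delta\sum_{m\in\Z}\int_{\R^n}|F^{(m)}(b)|\,\big(W_bF_{(m+1)}(x)\big)^r\,db,
\]
whose right side does not depend on $t$.

Integrate in $x$. By \eqref{W} and the identity $1+r=q_n=2p_n$,
\begin{align*}
\Big\|\sup_{1\le t\le2}D_{t,j}F\Big\|_{q_n}^{q_n}&\lesssim\sum_m\|F^{(m)}\|_1\|F_{(m+1)}\|_r^r\\
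&\le\|F\|_{p_n}^{p_n}\sum_m2^{m(1-p_n)}\int_{\{|F|\le2^{m+1}\}}|F|^r\\
&\lesssim\|F\|_{p_n}^{p_n}\int|F|^{r+1-p_n}=\|F\|_{p_n}^{q_n}.
\end{align*}
This proves Lemma \ref{l:key}.\qed

\section{Necessary conditions}\label{s:nec}

We place small bumps on a line. The maximal function then has a ridge along each hyperplane that bisects two of them, and we arrange for many distinct ridges at every scale.

\subsection{Ridges}

Write $x=(x_1,x')$ and $e_1=(1,0,\dots,0)$. Fix a non-zero radial function $\varphi\ge0$ in $C_c^\infty$, supported in $|x|\le\frac1{1000n}$. For a finite set $E\subset\Z$ let
\[
f_E(x)=\sum_{a\in E}\varphi(x-ae_1).
\]
Let $g$ be either $\Mf f_E$ or $\PP_1(\Delta f_E)$, where $\PP_1$ is the potential with $N=1$ and $\Omega=1$.

\begin{lemma}\label{l:ridge}
There is $L_0$, independent of $E$, with the following property. Let $L\ge L_0$, $a,b\in E$ and $z=\frac{a+b}2$. Suppose that $|a-z|\le2L$ and $\operatorname{dist}(z,E)\ge L/24$. Then, for $1\le p<\infty$,
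\[
\int_{R(z,L)}|\nabla g|^p\gtrsim L^{-(n-1)(p-1)},
\]
where $R(z,L)=[z,z+\frac14]\times\{4nL\le|x'|\le8nL\}$.
\end{lemma}

\begin{proof}
Since $g$ is Lipschitz, it suffices by H\"older's inequality to show that
\begin{equation}\label{jump}
g(z,x')-g(z+\tfrac14,x')\gtrsim L^{1-n},\qquad4nL\le|x'|\le8nL.
\end{equation}
Let $x=(x_1,x')$ with $x_1\in\{z,z+\frac14\}$. For $c\in E$ put $d_c=|c-x_1|$. If $L$ is large, then $d_c\ge L/25$, so $|x-ce_1|\le201n\,d_c$. Hence
\[
\big||x-ce_1|-|x-c'e_1|\big|=\frac{|d_c^2-d_{c'}^2|}{|x-ce_1|+|x-c'e_1|}\ge\frac{|d_c-d_{c'}|}{201n}.
\]
All differences $d_c-d_{c'}$ belong to $\frac12\Z$. So a sphere centred at $x$ can meet the bumps at $c$ and $c'$ only if $d_c=d_{c'}$. For $x_1=z+\frac14$ this forces $c=c'$, because $2x_1\notin\Z$. For $x_1=z$, a sphere that meets the bumps at $a$ and $b$ meets no other bump.

Let $g=\Mf f_E$. The function $\Mf\varphi$ is radial. Large spheres converge locally to hyperplanes, so
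\[
|x|^{n-1}\Mf\varphi(x)\longrightarrow\gamma:=|\Sp|^{-1}\max_s\int\varphi(s,y')\,dy'>0
\]
as $|x|\to\infty$. The points $ae_1\ne be_1$ have the same distance $d$ from $(z,x')$, and
\[
d^{n-1}\le\Big(1+\frac1{4n^2}\Big)^{(n-1)/2}|x'|^{n-1}\le\frac43|x'|^{n-1}.
\]
Thus, as $L\to\infty$,
\[
g(z,x')\ge\big(\tfrac32\gamma-o(1)\big)|x'|^{1-n},\qquad g(z+\tfrac14,x')\le(\gamma+o(1))|x'|^{1-n}.
\]
This gives \eqref{jump}.

For $g=\PP_1(\Delta f_E)$ the limit for one bump is $|\Sp|^{-1}\max_s|\int_{y_1>s}\Delta\varphi|$, which is again positive. A bump that the sphere does not meet contributes $O(|x-ce_1|^{-n-1})$ to $u(x,t)$, by two integrations by parts. These errors add up to $O(L^{-n})$, so the same argument applies.
\end{proof}

\subsection{Proofs of Theorems \ref{t:sob} and \ref{t:pot}: necessity}

We take for $E$ a random Cantor set of dimension $1/2$. Fix a large integer $\kappa$. Consider the words $v$ of length at most $\kappa$ in the signs $\pm$, and call $\kappa$ minus the length the \emph{height} of $v$. Put $c_\emptyset=0$. If $v$ has height $k\ge1$, put
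\[
c_{v\pm}=c_v\pm X_{v\pm},
\]
where $X_{v\pm}$ is uniformly distributed on the $4^{k-1}$ integers in $[4^k,\frac54\cdot4^k)$. All these variables are independent. Let $E_v$ be the set of the points $c_{v'}$, where $v'$ has height $0$ and extends $v$, and let $E=E_\emptyset$.

Since $\frac54\sum_{l=1}^{k-1}4^l\le\frac5{12}4^k$, for $v$ of height $k\ge1$ we have
\begin{equation}\label{tree}
\tfrac7{12}\,4^k\le\pm(a-c_v)\le\tfrac53\,4^k,\qquad a\in E_{v\pm}.
\end{equation}
In particular $\#E=2^\kappa$, and different sets $E_v$ of the same height have disjoint convex hulls. Consider the set of midpoints
\[
Z_v=\tfrac12(E_{v+}+E_{v-}).
\]
By \eqref{tree}, every $z\in Z_v$ satisfies $|z-c_v|\le\frac{13}{24}4^k$, so $\operatorname{dist}(z,E_v)\ge4^k/24$. The point $z$ lies in the convex hull of $E_v$, and $E\setminus E_v$ lies outside it. Hence $\operatorname{dist}(z,E)\ge4^k/24$, and Lemma \ref{l:ridge} applies with $L=4^k$ for all $k$ at least some fixed $k_0$. The regions $R(z,4^k)$ are pairwise disjoint. Therefore
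\begin{equation}\label{sum}
\|\nabla g\|_p^p\gtrsim\sum_{k=k_0}^\kappa4^{-k(n-1)(p-1)}\sum_{v\text{ of height }k}\#Z_v.
\end{equation}

To estimate $\#Z_v$, let $Y_v$ be the number of solutions of $a+b=a'+b'$ with $a,a'\in E_{v+}$ and $b,b'\in E_{v-}$. We index points by their words. Given $(a,b)\ne(a',b')$, consider the longest common prefix of $a,a'$ and that of $b,b'$. Let $l\in[1,k-1]$ be the larger of their heights. Then $a+b-a'-b'$ contains, with coefficient $\pm1$, a variable that is uniform on $4^{l-1}$ integers and independent of the other terms. So it vanishes with probability at most $4^{1-l}$.

There are $4^{k-1}$ pairs $(a,b)$, and for each of them at most $4^l$ pairs $(a',b')$ give the value $l$. It follows that
\[
\mathbb E\,Y_v\le4^{k-1}\big(1+4(k-1)\big)\le k4^k.
\]
The Cauchy--Schwarz inequality gives $\#Z_v\ge16^{k-1}/Y_v$. By Jensen's inequality, $\mathbb E\,\#Z_v\ge4^k/(16k)$.

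There are $2^{\kappa-k}$ words of height $k$. Taking expectations in \eqref{sum}, we find a realization of $E$ for which
\[
\|\nabla g\|_p^p\gtrsim2^\kappa\sum_{k=k_0}^\kappa\frac1k\,4^{k(\frac12-(n-1)(p-1))}.
\]
On the other hand, $\|\nabla f_E\|_p^p$ and $\|\Delta f_E\|_p^p$ are constant multiples of $2^\kappa$. If $p\le p_n$, then $(n-1)(p-1)\le\frac12$, and the sum tends to infinity with $\kappa$. This proves the negative statements in both theorems, including the endpoint $p=p_n$.\qed

\subsection{Proof of Proposition \ref{p:nec}}

By \eqref{bfp}, the assumed sparse bound implies \eqref{main} for $\rho<p<\tau'$. This interval is not empty, so Theorem \ref{t:sob} gives $\rho\ge p_n$.

Next take $E=\{-L,L\}$ for a large integer $L$, and let $h=\chi_{R(0,L)}$. Lemma \ref{l:ridge} gives $\int|\nabla\Mf f_E|\,h\gtrsim1$. A cube that meets the supports of both $f_E$ and $h$ has side length $\gtrsim L$. A dyadic lattice contains $O(1)$ such cubes of each size. Since $\frac1\rho+\frac1\tau>1$, summing over the sizes gives
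\[
1\lesssim L^{n(1-\frac1\rho-\frac1\tau)}\|\nabla f_E\|_\rho\|h\|_\tau\lesssim L^{n-\frac n\rho-\frac1\tau}.
\]
Letting $L\to\infty$ proves the second condition.\qed

\end{document}
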